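\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\usepackage[T1]{fontenc}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{cor}{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
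\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Growth of torsion for Shimura varieties\\ of Hodge-type at tame level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the cohomology of a compact Shimura variety of Hodge-type at any level between the principal and the Iwahori level $N$, where $N$ is squarefree. The mod $\ell$ Betti numbers outside the middle degree, for all $\ell\nmid N$, and the logarithm of the prime-to-$N$ torsion in all degrees are at most a constant times the volume divided by $N^{1-\varepsilon}$. This gives L\"uck approximation in every characteristic along these levels. It also gives the subexponential growth of torsion predicted by Bergeron--Venkatesh along every tower of them.
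\end{abstract}

\section{Introduction}

Hasse invariants are useful in the study of torsion classes because their non-vanishing loci are often affine. Scholze (\cite{Sch15}) and Goldring--Koskivirta (\cite{GK}) use this to attach Galois representations to torsion in the cohomology of Shimura varieties. In \cite{IK}, Imai--Koskivirta develop a uniform theory of partial Hasse invariants, obtained by pullback from the Schubert sections on $[B\backslash G/B]$. In this paper we pull back the same sections along other maps in order to answer a quantitative question: how many torsion classes does a Shimura variety have?

Let $(\mathbf G,\mathbf X)$ be a Shimura datum of Hodge-type with $\mathbf G^{\rm ad}$ anisotropic over $\QQ$. Let $K\subset\mathbf G(\AA_f)$ be a neat compact open subgroup. The Shimura variety $X_K$ is a compact complex manifold, whose dimension we denote by $d$. One expects the following as $K'\subset K$ shrinks:
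\begin{enumerate}
\item[(A)] $\dim H^i(X_{K'},\FF_\ell)=o([K:K'])$ for every prime $\ell$ and every $i\neq d$.
\item[(B)] $\log|H^i(X_{K'},\ZZ)_{\tors}|=o([K:K'])$ for every $i$.
\end{enumerate}
Statement (A) is L\"uck approximation in characteristic $\ell$ (see \cite{Luc}). Statement (B) is the Hermitian case of the conjecture of Bergeron--Venkatesh (\cite{BV}). The analogue of (A) fails for some closed manifolds of non-positive curvature (\cite{AOS}). Scholze's vanishing theorem for completed cohomology gives (A) along the principal levels $\ell^n$. For first homology in higher rank, see Fr\k{a}czyk (\cite{Fra}) and Slutsky (\cite{Slu}). Non-uniform lattices are treated in degrees below the $\QQ$-rank in \cite{ABFG}.

We obtain bounds in all degrees. Let $\Sigma$ be the finite set of primes fixed in \S\ref{sec-shim}. For $p\notin\Sigma$, the group $K$ has a hyperspecial factor $K_p=G(\ZZ_p)$. We say that an open subgroup $K'\subset K$ is \emph{of Borel type at $p$} if it contains the kernel of $K_p\to G(\FF_p)$ and its image in $G(\FF_p)$ lies in a Borel subgroup. For $N$ squarefree, the usual subgroups $K_0(N)$ (Iwahori level), $K_1(N)$ and $K(N)$ are of Borel type at each $p\mid N$.

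\begin{thm1}
There is a constant $C$, depending only on $(\mathbf G,\mathbf X)$ and $K$, with the following property. Let $N$ be squarefree and prime to $\Sigma$, and let $K'\subset K$ be of Borel type at each $p\mid N$. Put $\delta(N)=\prod_{p\mid N}(C/p)$.
\begin{enumerate}
\item[\textup{(1)}] For all primes $\ell\nmid N$ and all $i\ne d$,
\[\dim H^i(X_{K'},\FF_\ell)\le C\,\delta(N)\,[K:K'].\]
\item[\textup{(2)}] For all $i$,
\[\log|H^i(X_{K'},\ZZ[1/N])_{\tors}|\le C\,\delta(N)\log(2N)\,[K:K'].\]
\end{enumerate}
\end{thm1}

Here $\delta(N)=O_\varepsilon(N^{\varepsilon-1})$. The integer $N$ may be prime, and $K'$ is arbitrary away from $N$. The exponent of $N$ in (1) cannot be improved in general (\S\ref{sec-ex}).

\begin{cor}
Let $(N_j,K_j')$ be a sequence of pairs as in Theorem 1, with $N_j\to\infty$.
\begin{enumerate}
\item[\textup{(1)}] Statement \textup{(A)} holds along $K_j'$ for every prime $\ell$. Moreover, $\dim H^d(X_{K_j'},\FF_\ell)/[K:K'_j]$ tends to $(-1)^d\chi(X_K)$.
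\item[\textup{(2)}] Let $p_j$ be the largest prime factor of $N_j$. Statement \textup{(B)} holds for the prime-to-$p_j$ torsion. It holds for all of the torsion if $N_j/p_j\to\infty$, and in particular if $N_j\mid N_{j+1}$ for all $j$.
\end{enumerate}
\end{cor}

We do not prove (A) and (B) for arbitrary congruence subgroups. Nor do we bound the $p$-primary torsion when $N=p$ is prime.

We now describe the proof. First, cohomology with coefficients in a Gelfand--Graev module of $G(\FF_p)$ is concentrated in degree $d$ (Theorem \ref{thm-GG}). This belongs to the circle of generic vanishing theorems started by Caraiani--Scholze (\cite{CS}; see also \cite{DHKZ,YZ,AHTW}). We deduce it from the Igusa stack of \cite{DHKZ}, using the cancellation that underlies the geometric Casselman--Shalika formula (\cite{FGV}).

This vanishing does not give Theorem 1 directly. Gelfand--Graev modules are projective, whereas the permutation module of the Iwahori level may have no projective summand when $\ell$ divides $|G(\FF_p)|$. For a fixed $\ell$, this happens for a positive proportion of the primes $p$. The next theorem deals with this difficulty. A simple module is called generic if it is a quotient of a Gelfand--Graev module.

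\begin{thm2}[Theorem \ref{thm-finite}]
Let $G$ be a connected reductive group over $\FF_p$ with connected center and $\nu$ positive roots. Assume that $p$ is large and $\ell\ne p$. Let $\pi$ be a generic simple $\overline\FF_\ell[G(\FF_p)]$-module. Then $\dim\pi=p^\nu+O(p^{\nu-1})$, and $\pi$ is a quotient of $H^0(P)$ for a bounded complex $P$ in degrees $\le0$ such that
\begin{enumerate}
\item[\textup{(1)}] the terms of $P$ are summands of sums of Gelfand--Graev modules,
\item[\textup{(2)}] $H^*(P)$ has $O(1)$ generic composition factors, and its other composition factors have total dimension $O(p^{\nu-1})$.
\end{enumerate}
The lower bound on $p$ and the constants depend only on the root datum.
\end{thm2}

We construct $P$ by Deligne--Lusztig induction of an averaged Whittaker sheaf. The construction draws on Bezrukavnikov--Braverman--Mirkovi\'c (\cite{BBM}), on Dudas (\cite{Dud}), and on the tilting representations of Eteve and Zhu (see \cite{Ete}). What we need from it are estimates that are uniform in $p$ and $\ell$.

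\section{Preliminaries and reminders}

\subsection{Notation}\label{sec-not}

Let $G$ be a connected reductive group over $\FF_p$ or $\ZZ_p$, with a rational Borel pair $(B,T)$.
\begin{itemize}
\item We write $B=TU$, and $B^+=TV$ for the opposite Borel subgroup. As in \cite{IK}, the positive roots are those of $B^+$. Put $\nu=\dim V$ and $r=\dim T$.
\item $W$ is the Weyl group, $|w|$ the length of $w$, and $w_0$ the longest element. We write $F$ for the Frobenius, so that $G^F=G(\FF_p)$.
\item $\ell\ne p$ is a prime and $\Lambda=\overline\FF_\ell$. We fix a character $\psi_0\colon\QQ_p\to\Lambda^\times$ that is trivial on $p\ZZ_p$ but not on $\ZZ_p$.
\item A \emph{nondegenerate character} is $\psi=\psi_0\circ\phi$, where $\phi\colon V\to\GG_{\rm a}$ is a rational linear form in the simple root coordinates, all of whose coefficients are units. The modules $\Gamma_\psi=\Ind_{V^F}^{G^F}\psi$ are the \emph{Gelfand--Graev modules}. They are projective, and their family is stable under duality.
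\end{itemize}
Modules over finite or compact groups are smooth and finite-dimensional.

\subsection{Shimura varieties}\label{sec-shim}

Fix a Siegel embedding $\mathbf G\subset{\rm GSp}_{2g}$. Choose a finite set of primes $\Sigma$ such that, for $p\notin\Sigma$, the closure $G$ of $\mathbf G$ in ${\rm GSp}_{2g,\ZZ_p}$ is reductive and $K=K^pK_p$ with $K_p=G(\ZZ_p)$. We also include in $\Sigma$ the primes below a bound depending on the root datum of $\mathbf G$, which comes from Theorem \ref{thm-finite}.

For $K'\subset K$ open, the map $X_{K'}\to X_K$ is a covering of degree $[K:K']$. Each $K$-module $M$ defines a local system on $X_K$, and $H^i(X_{K'},R)=H^i(X_K,R[K/K'])$ for any ring $R$. Fix a triangulation of $X_K$, with $c_0$ simplices. For $M$ over $\Lambda$ we have
\begin{equation}\label{eq-trivial}
\dim H^i(X_K,M)\le c_0\dim M .
\end{equation}

\subsection{Schubert sections}\label{sec-schub}

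An ample line bundle on a partial flag variety of $G$ has a nonzero $B^+$-eigensection $h$, unique up to a scalar. By Chevalley's formula, the non-vanishing locus of $h$ is the open $B^+$-orbit. Up to translation, these are the Schubert sections of \cite[\S5.1]{IK}. In \S\ref{sec-open} we pull back $h$ by the Hodge--Tate period map. Pulling back the analogous sections on Schubert varieties by the Lang map gives the proof of Deligne--Lusztig that their varieties are affine, a fact we use in \S\ref{sec-finite}.

\section{Gelfand--Graev coefficients}

\subsection{The period map}

Fix $p\notin\Sigma$. In this section we prove the following.

\begin{theorem}\label{thm-GG}
Let $\psi$ be a nondegenerate character and $M'$ a $\Lambda[K^p]$-module. Then $H^i(X_K,\Gamma_\psi\otimes M')=0$ for all $i\ne d$.
\end{theorem}

We lift $\phi$ to $\ZZ_p$, so that $\psi$ is also a character of $V(\QQ_p)$. We work over $\CC_p\simeq\CC$ and use the \'etale cohomology of diamonds and v-stacks (\cite{Sch17}). Until the end of \S\ref{sec-descent}, assume that $K^p$ is sufficiently small.

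Let $\Fl$ be the flag variety of the Shimura datum, which has dimension $d$. Its integral model embeds in the Lagrangian Grassmannian, and this defines a norm on $\Ocal(1)$. We use two results.
\begin{enumerate}
\item[(a)] (\cite[Theorem 4.1.1]{Sch15}, \cite[Theorem 2.1.3]{CS}) There is a perfectoid space $Y\sim\varprojlim_{K_p'}X_{K^pK_p'}$ with a $G(\QQ_p)$-equivariant map $\pi_{\rm HT}\colon Y\to\Fl$, and $\pi_{\rm HT}^*\Ocal(1)$ is the Hodge line bundle $\omega$. The space $\Fl$ is covered by affinoids $\{|x_J|=1\}$, for certain Pl\"ucker coordinates $x_J$. Their preimages $Y_J\subset Y$ are affinoid and come from affinoids at all sufficiently small levels. The ring $\Ocal^+(Y_J)$ is the $p$-adic completion of the union of the corresponding rings at finite level.
\item[(b)] (\cite[Theorem I]{DHKZ}) Identify $\Fl$ with a minuscule Schubert cell of the $B_{\rm dR}^+$-Grassmannian. Then $\pi_{\rm HT}$, with its $G(\QQ_p)$-action, is the base change of a map of v-stacks ${\rm Igs}\to\Bun_G$ along the Beauville--Laszlo map $\Fl\to\Bun_G$. Here $G(\QQ_p)$ acts trivially on ${\rm Igs}$. The cited theorem concerns the good reduction locus, which is all of $Y$ in the compact case.
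\end{enumerate}
Put $\Fcal=R\pi_{{\rm HT},*}\Lambda$. The map $\pi_{\rm HT}$ is proper. By (b) and base change (\cite[Proposition 17.6]{Sch17}), the complex $\Fcal$ on $[\Fl/G(\QQ_p)]$ is a pullback from $\Bun_G$.

Let $\xi$ generate the kernel of $B_{\rm dR}^+\to\CC_p$, and write $L^+$ for positive loop groups. The $V$-orbits in $\Fl$ are the affine spaces $\Fl_\lambda=L^+V\cdot\xi^\lambda$, where $\lambda$ runs over a $W$-orbit of minuscule cocharacters. The orbit $\Fl_\lambda$ has one coordinate for each positive root $\alpha$ with $\langle\alpha,\lambda\rangle=1$. It is open if and only if $\lambda$ is dominant.

\subsection{The open cell}\label{sec-open}

\begin{lemma}\label{lem-open}
If $\lambda$ is dominant, then $H^i_c(\Fl_\lambda,\Fcal)=0$ for $i<d$.
\end{lemma}

\begin{proof}
Let $h$ be the Schubert section of $\Ocal(1)$, scaled to be integral with nonzero reduction. Then $D=\{|h|=1\}$ is the closed unit polydisc in $\Fl_\lambda$.

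We first show that $\pi_{\rm HT}^{-1}(D)$ comes from an affinoid at finite level. Approximate the sections $x_{J'}|_{Y_J}$ and $h|_{Y_J}$ modulo $p$ at some level $K_p'$. By \cite[Lemma 2.1.1]{Sch15}, the formal spectra of the rings $\Ocal^+$ of the affinoids in (a) glue to a projective formal model of $X_{K^pK_p'}$. The approximations of the $x_J$ generate an ample model $\mathfrak L$ of $\omega$. The approximations of $h$ agree modulo $p$ on overlaps, so they glue to a section of $\mathfrak L/p$. The non-vanishing locus of this section is affine. Its generic fiber $D_{K_p'}$ is therefore a smooth affinoid, with preimage $\pi_{\rm HT}^{-1}(D)$ in $Y$. The same holds at all smaller levels.

The cohomology of a $d$-dimensional affinoid vanishes above degree $d$ (\cite[Theorem 7.3]{BM}). By Poincar\'e duality (\cite[\S7.5]{Hub}), we get $H^i_c(D_{K_p'},\Lambda)=0$ for $i<d$. Passing to the limit and using proper base change gives $H^i_c(D,\Fcal)=0$ for $i<d$.

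Let $\eta$ be the sum of the positive coroots and put $t=\eta(p)^{-1}\in T(\QQ_p)$. The polydiscs $t^nD$ form an increasing open cover of $\Fl_\lambda$. Hence $H^i_c(\Fl_\lambda,\Fcal)=\varinjlim_nH^i_c(t^nD,\Fcal)$, and the lemma follows by equivariance.
\end{proof}

\subsection{The other cells}

For a smooth representation $\Pi$ of $V(\QQ_p)$, write $\Pi_\psi$ for its largest quotient on which $V(\QQ_p)$ acts by $\psi$. This functor is exact, because $V(\QQ_p)$ is a union of pro-$p$ groups.

\begin{lemma}\label{lem-closed}
If $\lambda$ is not dominant, then $H^i_c(\Fl_\lambda,\Fcal)_\psi=0$ for all $i$.
\end{lemma}

\begin{proof}
Put $\Xcal=[\Fl_\lambda/V(\QQ_p)]$ and $m=\dim\Fl_\lambda$. Let $\Lcal_\psi$ be the rank one local system on $\Xcal$ defined by $\psi$. Sheaves on $[*/V(\QQ_p)]$ are smooth representations (\cite[Theorem V.1.1]{FS}). By Poincar\'e duality for $\Xcal\to[*/V(\QQ_p)]$, the dual of $R\Gamma_c(\Fl_\lambda,\Fcal)_\psi$ is $R\Hom_\Xcal(\Fcal,\Lcal_\psi[2m])$. We show that this complex vanishes.

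On the Fargues--Fontaine curve, the sheafified cohomology of $\Ocal$ is $\QQ_p$ in degree $0$ (\cite[Proposition II.2.5]{FS}). Hence the stack of $V$-bundles is $[*/V(\QQ_p)]$. Thus $\Xcal$ classifies a $V$-bundle $\Ecal_0$ together with a modification $\Ecal$ of the associated $B^+$-bundle, of relative position $L^+V\xi^\lambda L^+V$.

Let $\Zcal$ be the stack of $B^+$-bundles whose $T$-bundle is identified with the modification of the trivial $T$-bundle by $\xi^\lambda$. Let $f\colon\Xcal\to\Zcal$ send $(\Ecal_0,\Ecal)$ to $\Ecal$. The map $\Xcal\to\Bun_G$ factors through $f$, so $\Fcal|_\Xcal$ is a pullback by $f$. By adjunction it suffices to show $Rf_*\Lcal_\psi=0$. For this we check that $R\Gamma(\Xcal\times_\Zcal S,\Lcal_\psi)=0$ for every strictly totally disconnected $S\to\Zcal$.

Trivialize $\Ecal$ over $B_{\rm dR}^+(S)$, compatibly with its $T$-bundle. Then $\Xcal\times_\Zcal S$ is $L^+V\xi^{-\lambda}L^+V/L^+V$. This is an affine space over $S$, with coordinates $z_\alpha$ indexed by the positive roots $\alpha$ such that $\langle\alpha,\lambda\rangle=-1$. The bundle $\Ecal_0$ at the point $z$ is obtained from the bundle at $0$ by regluing with $\prod_\alpha u_\alpha(\xi^{-1}\tilde z_\alpha)$. Here $u_\alpha$ is the root homomorphism and $\tilde z_\alpha$ is a lift of $z_\alpha$.

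The $\GG_{\rm a}$-bundle $\phi_*\Ecal_0$ is therefore changed by the principal part $\xi^{-1}l(z)$, where $l$ is the linear form in the simple root coordinates induced by $\phi$. Since $\lambda$ is not dominant, some simple root occurs among the $\alpha$. Hence $l\ne0$.

Let $\Rcal$ be the local system on $\AA^1$ obtained by applying $\psi_0$ to the $\QQ_p$-torsor
\[0\to\QQ_p\to H^0(\Ocal(1))\to\AA^1\to0,\]
where the last map is the principal part. This is the sheaf studied by Ramero (\cite{Ram}). We have shown that on $\Xcal\times_\Zcal S$, the sheaf $\Lcal_\psi$ is $(\pm l)^*\Rcal$ tensored with a rank one local system from $S$. Take $l$ as one of the coordinates and push forward along this coordinate. By Poincar\'e duality and base change, it remains to prove that $R\Gamma_c(\AA^1,\Rcal^{\pm1})=0$.

The pullback of $\Rcal$ by addition is $\Rcal\boxtimes\Rcal$. Integrating over one variable shows that $\Rcal\otimes H^i_c(\AA^1,\Rcal)$ is a constant sheaf. But $\Rcal$ has no nonzero global section, since $H^0(\Ocal(1))$ is a perfectoid open disc and so is connected. Hence $H^i_c(\AA^1,\Rcal)=0$. The same argument applies to $\Rcal^{-1}$.
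\end{proof}

\subsection{Descent to finite level}\label{sec-descent}

Let $K_p^+$ be the kernel of $K_p\to G^F$, and let $I\subset K_p$ be the preimage of $V^F$. View $\psi$ as a character of the pro-$p$ group $I$, with idempotent $e$. The next lemma is a known fact about depth zero representations (compare \cite{DHKM}). We include a proof.

\begin{lemma}\label{lem-inj}
For every smooth representation $\Pi$ of $G(\QQ_p)$, the map $e\Pi\to\Pi_\psi$ is injective.
\end{lemma}

\begin{proof}
Let $x\in e\Pi$ map to zero. Then $\sum_{u\in V'/V(\ZZ_p)}\psi(u)^{-1}ux=0$ for some compact open subgroup $V'\supset V(\ZZ_p)$ of $V(\QQ_p)$. Applying $e$, we see that it suffices to show $eux=0$ for $u\in V(\QQ_p)\setminus V(\ZZ_p)$.

Write $u=atk$ with $a\in I$, $k\in K_p$ and $t=\eta(p)$, where $\eta$ is a rational cocharacter of $T$. Suppose that $\eta$ is dominant. The Iwahori decomposition gives $ItK_p=V(\ZZ_p)tK_p$. The Iwasawa decomposition then forces $\eta=0$ and $u\in K_p$, which is excluded.

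So $\langle\alpha,\eta\rangle<0$ for some relative simple root $\alpha$. The $\ZZ_p$-points of the root group of $\alpha$ lie in $tK_p^+t^{-1}$, so they fix $tkx$. The character $\psi$ is nontrivial on them. Hence $etkx=0$, and so $eux=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-GG}]
The complex $R\Gamma(Y,\Lambda)$ has a finite $V(\QQ_p)$-equivariant filtration with graded pieces $R\Gamma_c(\Fl_\lambda,\Fcal)$. Lemmas \ref{lem-open} and \ref{lem-closed} give $H^i(Y,\Lambda)_\psi=0$ for $i<d$. By Lemma \ref{lem-inj}, we get $H^i(X_K,\Gamma_{\psi^{-1}})=eH^i(Y,\Lambda)=0$ for $i<d$ and all $\psi$.

Now let $K^p$ and $M'$ be arbitrary. Choose a sufficiently small open normal subgroup of $K^p$ acting trivially on $M'$. The Hochschild--Serre spectral sequence gives the theorem for $i<d$. The case $i>d$ follows by Poincar\'e duality.
\end{proof}

\section{Generic modules of finite reductive groups}\label{sec-finite}

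\subsection{Statement}

In this section, $G$ is any connected reductive group over $\FF_p$ with connected center. Varieties are taken over $\overline\FF_p$. Implied constants depend only on the root datum, and we assume that $p$ is large in terms of the root datum.

Since the center is connected, there is a single Gelfand--Graev module $\Gamma_\psi$ up to isomorphism, and it is self-dual. Put $m(M)=\dim\Hom(\Gamma_\psi,M)$, and define $m$ in the same way in characteristic $0$. The function $m$ is additive, invariant under duality, and compatible with reduction modulo $\ell$. A simple module $S$ is generic if and only if $m(S)\ne0$.

Let $\wp(g)=g^{-1}F(g)$ be the Lang map. Let $X(w)=\wp^{-1}(BwB)/B\subset\Bcal=G/B$ be the Deligne--Lusztig variety, and $T^{wF}$ the corresponding finite torus. For an ordinary character $\theta$ of $T^{wF}$, let $R_w^\theta$ be $(-1)^{|w|}$ times the Deligne--Lusztig character. We recall the following from \cite[Theorems 4.2, 7.1, 9.7, 10.7]{DL}.
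\begin{enumerate}
\item[(i)] $X(w)$ is smooth of dimension $|w|$. It is affine, since $p$ is large.
\item[(ii)] $R_w^\theta$ has degree $p^\nu+O(p^{\nu-1})$. Its reduction modulo $\ell$ depends only on $w$ and on the reduction of $\theta$.
\item[(iii)] The Gelfand--Graev character is multiplicity free and equals $|W|^{-1}\sum_{w,\theta}R_w^\theta$.
\item[(iv)] Each $R_w^\theta$ has exactly one generic constituent. This constituent has multiplicity one and depends only on the geometric conjugacy class of $(w,\theta)$.
\end{enumerate}
By (iii), we have $m(S)\le1$ for each simple $\Lambda[G^F]$-module $S$. Define an additive function $\|\cdot\|$ on modules by
\[\|S\|=\begin{cases}p^{\nu-1}&\text{if $S$ is simple and generic,}\\ \dim S&\text{if $S$ is simple and not generic.}\end{cases}\]
With this notation, Theorem 2 reads as follows.

\begin{theorem}\label{thm-finite}
Let $\pi$ be a generic simple $\Lambda[G^F]$-module.
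\begin{enumerate}
\item[\textup{(1)}] One has $\dim\pi=p^\nu+O(p^{\nu-1})$.
\item[\textup{(2)}] There is a bounded complex $P$ in degrees $\le0$, whose terms are summands of sums of copies of $\Gamma_\psi$, such that $\pi$ is a quotient of $H^0(P)$ and $\sum_j\|H^j(P)\|=O(p^{\nu-1})$.
\end{enumerate}
\end{theorem}

Part (1) gives a constant $c_1$ such that, for every module $M$,
\begin{equation}\label{eq-norm}
\|M\|\le\dim M-(p^\nu-c_1p^{\nu-1})\,m(M).
\end{equation}

\subsection{Cohomology of Deligne--Lusztig varieties}

\begin{lemma}\label{lem-small}
Let $\Ecal$ be the rank one local system on $X(w)$ attached to a character $T^{wF}\to\Lambda^\times$. Then $H^i_c(X(w),\Ecal)$ is zero for $i<|w|$, and has dimension $O(p^{\nu-1})$ for $i>|w|$.
\end{lemma}

\begin{proof}
The first assertion is Artin's vanishing theorem. For the second, embed $\Bcal$ anticanonically. Let $H_k\subset\Bcal$ be the intersection of $k$ general hyperplanes, and put $Z_k=X(w)\cap H_k$. This is a smooth affine variety. Let $b_k=\dim H^*(Z_k,\Ecal^\vee)$.

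By Deligne's weak Lefschetz theorem (\cite[Appendix]{Kat}), restriction from $Z_k$ to $Z_{k+1}$ is injective in degrees below $\dim Z_k$. Hence $b_k\le|\chi(Z_k,\Ecal^\vee)|+2b_{k+1}$. By duality, the dimensions to be estimated are at most $b_1$. Since $\Ecal$ has order prime to $p\ell$, we have $\chi(Z_k,\Ecal^\vee)=\chi(Z_k)$ by \cite[Theorem 3.2]{DL}. It thus suffices to show that $\chi(Z_k)=O(p^{\nu-1})$ for $k\ge1$.

Let $Q$ be the Bott--Samelson variety of chains $(B_0,\dots,B_n)$ in $\Bcal$ attached to a reduced expression of $w$. Let $D\subset Q$ be its normal crossings boundary. Define $\overline Z_k\subset Q$ by the conditions $B_n=F(B_0)$ and $B_0\in H_k$. Then $Z_k=\overline Z_k\setminus D$.

Consider the map $g\mapsto\wp(g)B$ from the preimage of $H_k$ in $G$ to $\Bcal$. It is $B$-equivariant. It is transverse to the $B$-orbits, because $H_k$ is transverse to all the $X(v)$ by Bertini's theorem. So this map is smooth. It follows that $\overline Z_k$ is smooth of the expected dimension and transverse to the strata of $D$. The logarithmic Gauss--Bonnet formula gives
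\[\chi(Z_k)=\int_Q\gamma\cdot\frac{y^k}{(1+y)^k}\cdot\frac{c(T_Q(-\log D))}{c(\pr_n^*T_\Bcal)},\]
where $y$ is the pullback of the hyperplane class by $\pr_0$, and $\gamma$ is the pullback of the class of the graph of $F$.

Let $x_v$ be the Schubert class of codimension $|v|$, and let $(x_v^\vee)$ be the dual basis. Then
\[\gamma=\sum_{v\in W}p^{|v|}\,\pr_0^*(x_{\sigma(v)})\,\pr_n^*(x_v^\vee)\]
for a diagram automorphism $\sigma$. The term $v=w_0$ is killed by $y$. The intersection numbers that remain depend only on the root system and on $\sigma$. This proves the estimate.
\end{proof}

\subsection{Whittaker sheaves}

A \emph{Kummer sheaf} is a rank one $\Lambda$-local system on $T$ that is trivialized by $t\mapsto t^n$ for some $n$ prime to $p$. We also view it as a sheaf on $B$. For Kummer sheaves $\Lcal,\Mcal$, let $\Hcal_{\Lcal,\Mcal}$ be the derived category of constructible complexes on $G$ that are $(B,\Lcal)$-equivariant on the left and $(B,\Mcal)$-equivariant on the right.

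The cell $BwB$ supports a nonzero such complex only if $\Lcal\simeq w\Mcal$. In that case it carries a unique simple equivariant local system $\Ecal_{w,\Mcal}$, which has rank one. Let $\Delta_w$ and $\nabla_w$ be the $!$- and $*$-extensions of $\Ecal_{w,\Mcal}[|w|]$. Convolution along $G\times^BG\to G$ has unit $\Delta_1$. It satisfies $\Delta_v*\Delta_w\simeq\Delta_{vw}$ and $\nabla_v*\nabla_w\simeq\nabla_{vw}$ when the lengths add, and $\Delta_w$ has inverse $\nabla_{w^{-1}}$ (see \cite[\S3]{LY}, and \cite{San} for modular coefficients). In particular,
\begin{equation}\label{eq-ringel}
\Delta_w*\nabla_{w_0}\simeq\nabla_{ww_0}.
\end{equation}

Let $\Acal$ be the pullback to $V$, by $\phi$, of the Artin--Schreier sheaf of $\psi_0$. Let $\Wcal_\Mcal$ be the extension by zero to $G$ of the sheaf $\Acal\boxtimes\Mcal$ on $VB$.

\begin{lemma}\label{lem-whit}
For all $w$ and $\Mcal$, one has $\Wcal_\Mcal*\Delta_w\simeq\Wcal_\Mcal*\nabla_w\simeq\Wcal_{w^{-1}\Mcal}$, and
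\[R\Gamma_c(V\cap BwB,\Acal\otimes\Ecal_{w,\Mcal})\simeq\Lambda[-|w|].\]
\end{lemma}

\begin{proof}
Let $s$ be a simple reflection. The complex $\Wcal_\Mcal*\Delta_s$ is $(V,\Acal)$-equivariant on the left. For $v\ne1$, the stabilizer of $vB$ in $V$ contains a simple root group. Hence the complex vanishes outside $VB$, and it is determined by its stalk at $1$. This stalk is $R\Gamma_c(\GG_{\rm m},\Kcal)[1]$, where $\Kcal$ is the product of a nontrivial Artin--Schreier sheaf and a Kummer sheaf. It is therefore $\Lambda$.

The first assertion follows by induction on $|w|$ and by the invertibility of $\Delta_w$. The second follows by taking the stalk at $1$ of the convolution with $\Delta_{w^{-1}}$.
\end{proof}

Let $a\colon B\times G\to G$ be the multiplication map. Define
\[\Xi_{\Lcal,\Mcal}=a_!(\Lcal\boxtimes\Wcal_\Mcal)[2\nu+2r]\in\Hcal_{\Lcal,\Mcal}.\]

\begin{lemma}\label{lem-Xi}\
\begin{enumerate}
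\item[\textup{(1)}] $\Xi_{\Lcal,\Mcal}$ is a successive extension of at most $2^r|W|$ objects $\Delta_w[j]$ with $j\ge0$.
\item[\textup{(2)}] It is also a successive extension of objects $\nabla_w[j]$ with $j\ge0$.
\item[\textup{(3)}] Let $w$ be minimal for the Bruhat order subject to $\Lcal\simeq w\Mcal$. Then $\Delta_w\simeq\nabla_w$, and there is a map $\Xi_{\Lcal,\Mcal}\to\Delta_w$ whose fiber is an extension as in \textup{(1)}.
\end{enumerate}
\end{lemma}

\begin{proof}
The stalk of $\Xi_{\Lcal,\Lcal}$ at $1$ is $R\Gamma_c(B,\Lambda)[2\nu+2r]$. Its cohomology has total dimension $2^r$, lies in degrees $\le0$, and is one-dimensional in degree $0$.

Assume $\Lcal\simeq w\Mcal$. Lemma \ref{lem-whit} gives $\Xi_{\Lcal,\Mcal}*\Delta_{w^{-1}}\simeq\Xi_{\Lcal,\Lcal}$. The stalk of the left side at $1$ is an integral over the affine space $BwB/B$, and equals $(\Xi_{\Lcal,\Mcal})_{\dot w}[-|w|]$. Thus $(\Xi_{\Lcal,\Mcal})_{\dot w}\simeq(\Xi_{\Lcal,\Lcal})_1[|w|]$. Filtering by cells and then by cohomology sheaves proves (1).

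Lemma \ref{lem-whit} also gives $\Xi_{\Lcal,\Mcal}\simeq\Xi_{\Lcal,w_0\Mcal}*\nabla_{w_0}$. So (2) follows from (1) and \eqref{eq-ringel}.

In (3), every object of $\Hcal_{\Lcal,\Mcal}$ vanishes on the boundary of $BwB$. Hence $\Delta_w\simeq\nabla_w$. The required map is restriction to $\overline{BwB}$, followed by projection to the top cohomology sheaf.
\end{proof}

\subsection{Complexes of Gelfand--Graev modules}

For $\Kcal\in\Hcal_{F^*\Mcal,\Mcal}$, the complex $\wp^*\Kcal$ descends to a $G^F$-equivariant complex on $\Bcal$. We write $\ch(\Kcal)\in D^b(\Lambda[G^F])$ for its cohomology.

Put $W_\Mcal=\{w\in W\mid F^*\Mcal\simeq w\Mcal\}$. For fixed $w$, the sheaves $\Mcal$ with $w\in W_\Mcal$ are those trivialized by the Lang isogeny of $T$ with kernel $T^{wF}$. They correspond bijectively to the characters $\theta$ of $T^{wF}$ of order prime to $\ell$. The pairs $(w,\theta)$ that arise from a given $\Mcal$ are geometrically conjugate (\cite[5.4]{DL}).

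Let $\Ecal$ be the local system on $X(w)$ obtained from $\Ecal_{w,\Mcal}$. Since $\wp$ is \'etale, we have
\[\ch(\Delta_w)=R\Gamma_c(X(w),\Ecal)[|w|],\qquad\ch(\nabla_w)=R\Gamma(X(w),\Ecal)[|w|].\]
The first complex lies in degrees $\ge0$, and the second in degrees $\le0$. We normalize the above bijection so that the class of $\ch(\Delta_w)$ is the reduction of $R_w^\theta$. Define
\[P_\Mcal=\ch(\Xi_{F^*\Mcal,\Mcal}).\]

\begin{proposition}\label{prop-P}
The object $P_\Mcal$ is represented by a bounded complex in degrees $\le0$ whose terms are summands of sums of copies of $\Gamma_\psi$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-Xi}(2), the cohomology of $P_\Mcal$ lies in degrees $\le0$.

We have $\wp(gb)=b^{-1}\wp(g)F(b)$, and $\Wcal_\Mcal$ is $(B,\Mcal)$-equivariant on the right. By base change, $\wp^*\Xi_{F^*\Mcal,\Mcal}$ descends to the $!$-pushforward of $\wp^*\Wcal_\Mcal[2\nu+2r]$ along $G\to\Bcal$. Hence
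\[P_\Mcal=R\Gamma_c(G,\wp^*\Wcal_\Mcal)[2\nu+2r].\]
This is a perfect complex, because $\wp$ is a $G^F$-torsor. Consider its minimal representative by projective modules. The projective cover of a generic simple module is a summand of $\Gamma_\psi$. So it suffices to prove that $P_\Mcal\otimes^L_{\Lambda[G^F]}S=0$ for each non-generic simple module $S$.

Let $\Scal$ be the local system on $G$ attached to $S$ by the torsor $\wp$. Let $\Dcal$ be its $!$-pushforward to $G/U$. View $V\times T$ as an open subset of $G/U$, and put $\Ccal=\pr_{T,!}(\Acal\otimes\Dcal|_{V\times T})$. For every Kummer sheaf $\Mcal$, we have
\begin{equation}\label{eq-mellin}
P_\Mcal\otimes^L_{\Lambda[G^F]}S=R\Gamma_c(T,\Ccal\otimes\Mcal)[2\nu+2r].
\end{equation}
We prove that $\Ccal=0$, by computing its rank and then its cohomological amplitude.

The complex $\Dcal$ is equivariant for the action $b\cdot xU=bxF(b)^{-1}U$ of $B$. This action is transitive on $BwB/U$, and the stabilizer has the abelian component group $T^{wF}$. So the cohomology sheaves of $\Dcal$ on this cell are successive extensions of sheaves $\Ecal_{w,\Mcal'}$. By Lemma \ref{lem-whit}, the extension by zero of $\Ecal_{w,\Mcal'}$ contributes $\Mcal'[-|w|]$ to $\Ccal$. Hence the cohomology sheaves of $\Ccal$ are successive extensions of Kummer sheaves, and
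\[\sum_j(-1)^j\rank\Hcal^j(\Ccal)=\sum_{w\in W}(-1)^{|w|}\chi_c(\dot wU,\Scal).\]
The variety $\wp^{-1}(\dot wU)$ is an affine space bundle over the Deligne--Lusztig $T^{wF}$-torsor on $X(w)$. So the $\ell$-adic cohomology with compact support of $\wp^{-1}(\dot wU)$ is a perfect complex with character $(-1)^{|w|}\sum_\theta R_w^\theta$. By (iii), the right side above equals $|W|\,m(S)$, which is zero.

The stalk of $\Ccal$ at $t$ is the compactly supported cohomology of a local system on $VtU\simeq\AA^{2\nu}$. By Artin's theorem, $\Ccal$ lies in degrees $\ge2\nu$. Suppose that $\Ccal\ne0$, and let $b$ be maximal with $\Hcal^b(\Ccal)\ne0$. This sheaf has a quotient of the form $\Mcal^{-1}$. For this $\Mcal$, we get $H_c^{b+2r}(T,\Ccal\otimes\Mcal)\ne0$. The left side of \eqref{eq-mellin} lies in degrees $\le0$, so $b\le2\nu$. Thus $\Ccal$ is a nonzero local system placed in a single degree. This contradicts the computation of its rank.
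\end{proof}

\subsection{Proof of Theorem \ref{thm-finite}}

Let $\Mcal$ be a Kummer sheaf with $W_\Mcal\ne\emptyset$, and choose a minimal $w\in W_\Mcal$. By Lemma \ref{lem-Xi}(3), the complex $M=\ch(\Delta_w)=\ch(\nabla_w)$ is a module placed in degree $0$. By (ii) and (iv), we have $\dim M=p^\nu+O(p^{\nu-1})$ and $m(M)=1$.

Consider the map $P_\Mcal\to M$ given by Lemma \ref{lem-Xi}(3). Its fiber is an extension of $O(1)$ complexes $\ch(\Delta_v)[j]$ with $j\ge0$. By Lemma \ref{lem-small}, the first cohomology of this fiber has dimension $O(p^{\nu-1})$. So the image $M_1$ of $H^0(P_\Mcal)\to M$ has codimension $O(p^{\nu-1})$ in $M$. By Proposition \ref{prop-P}, all simple quotients of $M_1$ are generic.

By Poincar\'e duality, $M^\vee$ is the module attached to $\Mcal^{-1}$ and $w$. The same argument therefore gives a quotient $M\to M_2$, with kernel of dimension $O(p^{\nu-1})$, such that all simple submodules of $M_2$ are generic.

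Let $\pi_\Mcal$ be the image of $M_1\to M_2$. It has dimension $p^\nu+O(p^{\nu-1})$, and its simple quotients and simple submodules are all generic. Since $m(\pi_\Mcal)\le1$, it is simple and generic. For the Steinberg module, this argument is close to that of Gow (\cite{Gow}). Note that $\pi_\Mcal$ is a quotient of $H^0(P_\Mcal)$.

Now let $\pi$ be any generic simple module. It is the unique generic composition factor of the reduction of some generic ordinary character. By (iii) and (iv), it is the unique generic term in the reduction of some $R_v^\theta$. By (ii), we may assume that $\theta$ has order prime to $\ell$, so that $(v,\theta)$ comes from a Kummer sheaf $\Mcal$. By (iv), we may then replace $v$ by the chosen minimal element of $W_\Mcal$. Thus $\pi\simeq\pi_\Mcal$. This proves part (1), and hence \eqref{eq-norm}.

For part (2), take $P=P_\Mcal$. Let $v\in W_\Mcal$. For $j\ne0$, the module $H^j(\ch\Delta_v)$ has dimension $O(p^{\nu-1})$. By part (1), it has no generic factor. It follows from (ii) and (iv) that $H^0(\ch\Delta_v)$ has dimension $p^\nu+O(p^{\nu-1})$ and exactly one generic factor. By \eqref{eq-norm}, we obtain $\sum_j\|H^j(\ch\Delta_v)\|=O(p^{\nu-1})$. We conclude by Lemma \ref{lem-Xi}(1) and Proposition \ref{prop-P}. \qed

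\section{Consequences}

We return to the Shimura variety. From now on, constants depend only on $(\mathbf G,\mathbf X)$ and $K$.

\subsection{Induced modules}\label{sec-induced}

Let $p\notin\Sigma$. The center $Z$ of $G$ may be disconnected, so we embed $G_{\FF_p}$ in $\widetilde G=(G\times T)/Z$. The group $\widetilde G$ has connected center $\widetilde Z$, and its root datum does not depend on $p$. By Mackey's formula, the Gelfand--Graev module of $\widetilde G^F$ restricts to a sum of Gelfand--Graev modules of $G^F$.

Let $\tau$ be a simple $B^F$-module, over $\Lambda$ or over $\CC$. By Clifford theory, $\tau$ is a summand of the restriction of a simple $\widetilde B^F$-module $\tilde\tau$. The index of $B^F\widetilde Z^F$ in $\widetilde B^F$ is at most $|\pi_0(Z)|$, so $\dim\tilde\tau=O(\dim\tau)$. Put
\[M=\Ind_{B^F}^{G^F}\tau,\qquad\widetilde M=\Ind_{\widetilde B^F}^{\widetilde G^F}\tilde\tau.\]
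Then $M$ is a summand of $\widetilde M|_{G^F}$. We have $\dim\widetilde M=(p^\nu+O(p^{\nu-1}))\dim\tilde\tau$. Since $V^F$ has a free orbit on $\Bcal^F$, we also have $m(\widetilde M)\ge\dim\tilde\tau$. Over $\Lambda$, inequality \eqref{eq-norm} gives
\begin{equation}\label{eq-ind}
\|\widetilde M\|=O(p^{-1}\dim M).
\end{equation}

Over $\CC$, call an irreducible representation of $G^F$ generic if it contains some nondegenerate character of $V^F$. Each generic irreducible representation of $\widetilde G^F$ has dimension at least $p^\nu-O(p^{\nu-1})$, as one sees by reducing it modulo a prime $\ell\ne p$. By Clifford theory, its restriction to $G^F$ is a sum of generic representations. The same count therefore gives
\begin{equation}\label{eq-ind0}
\dim(\text{non-generic part of }M)=O(p^{-1}\dim M).
\end{equation}

\subsection{Betti numbers}

\begin{proposition}\label{prop-step}
There is a constant $c$ with the following property. Let $p\notin\Sigma$, $\ell\ne p$, and let $M'$ be a $\Lambda[K^p]$-module. Suppose that
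\[\dim H^i(X_K,M\otimes M')\le A\dim M\]
for all $\Lambda[G^F]$-modules $M$ and all $i>d$. Then for all $M$ induced from $B^F$ and all $i>d$, the same inequality holds with $A$ replaced by $cA/p$.
\end{proposition}

\begin{proof}
For a bounded complex $Q$ of $\widetilde G^F$-modules, put $h^i(Q)=\dim H^i(X_K,Q|_{G^F}\otimes M')$. By \eqref{eq-ind} and d\'evissage, it suffices to prove that $h^i(M)=O(A\|M\|)$ for all $\widetilde G^F$-modules $M$ and all $i>d$.

We argue by descending induction on $i$. The case $i>2d$ is trivial. We may assume that $M$ is simple. If $M$ is not generic, the bound is the hypothesis.

Assume that $M$ is generic. Take $P\to M$ as in Theorem \ref{thm-finite}, and let $Q$ be its fiber. Since $H^0(P)\to M$ is surjective, the cohomology of $Q$ lies in degrees $\le0$. Moreover, $\sum_j\|H^j(Q)\|=O(p^{\nu-1})$. The terms of $P$ lie in degrees $\le0$ and $i>d$, so Theorem \ref{thm-GG} gives $h^i(P)=0$. By the induction hypothesis,
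\[h^i(M)\le h^{i+1}(Q)\le\sum_{j\le0}h^{i+1-j}(H^j(Q))=O(Ap^{\nu-1})=O(A\|M\|).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem 1\textup{(1)}]
Write $K=K^N\times\prod_{p\mid N}K_p$. Consider the $K$-modules
\begin{equation}\label{eq-tensor}
M=M'\otimes\bigotimes_{p\mid N}M_p,
\end{equation}
where $M'$ is any $K^N$-module and each $M_p$ is induced from a Borel subgroup of $G(\FF_p)$. We claim that
\[\dim H^i(X_K,M)\le c_0\prod_{p\mid N}(c/p)\cdot\dim M\qquad(i>d).\]
For $N=1$ this is \eqref{eq-trivial}. For $p\mid N$, the claim for $N/p$ allows an arbitrary module at $p$. It thus provides the hypothesis of Proposition \ref{prop-step}, whose conclusion is the claim for $N$.

Since $K'$ is of Borel type, $\Lambda[K/K']$ is induced from a module of $K^N\times\prod_{p\mid N}B(\FF_p)$. Simple modules of this product are tensor products. So $\Lambda[K/K']$ has a filtration whose graded pieces are of the form \eqref{eq-tensor}. This proves the theorem for $i>d$. The case $i<d$ follows by Poincar\'e duality.
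\end{proof}

\subsection{Torsion}

Put $M=\ZZ[K/K']$. For $p\mid N$, put $n_p=|G(\FF_p)|$. Let $e_p$ be the sum of the central idempotents $e_\rho$ of the generic irreducible characters $\rho$ of $G(\FF_p)$. This set of characters is Galois stable, so $n_pe_p\in\ZZ[G(\FF_p)]$.

\begin{lemma}\label{lem-kill}
For $p\mid N$ and $i\ne d$, the element $n_p^2e_p$ annihilates $H^i(X_K,M)[1/p]$.
\end{lemma}

\begin{proof}
We may extend scalars to the ring of integers $\Ocal$ of a large finite extension of $\QQ_\ell$, where $\ell\ne p$. Let $\rho$ contain the nondegenerate character $\psi$. It does so with multiplicity one, by (iii) for $\widetilde G$. Let $e_\psi\in\Ocal[V^F]$ be the idempotent of $\psi$. The central element $z=\sum_{g\in G^F}ge_\psi g^{-1}$ acts on $\rho$ by $n_p/\dim\rho$. Hence
\[n_p^2e_\rho=\dim\rho\cdot(n_pe_\rho)\,z,\]
and it suffices to show that $z$ acts by zero on $H^i(X_K,M_\Ocal)$.

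The endomorphism $z$ of $M_\Ocal$ factors $K$-equivariantly through the map
\[M_\Ocal\to\Ocal[G^F]e_\psi\otimes_\Ocal e_\psi M_\Ocal,\qquad x\mapsto\sum_gge_\psi\otimes e_\psi g^{-1}x.\]
Here $K_p$ acts on the first factor and $K^p$ on the second. By Theorem \ref{thm-GG} and Nakayama's lemma, the target has no cohomology in degree $i$.
\end{proof}

\begin{proof}[Proof of Theorem 1\textup{(2)}]
The torsion subgroups in degrees $i$ and $2d+1-i$ have the same order, so we may assume $i>d$. Put
\[n=\prod_{p\mid N}n_p,\qquad f=\prod_{p\mid N}(1-e_p),\qquad L=nfM\subset M.\]
We have $\log n=O(\log N)$. The module $M\otimes\CC$ is a sum of modules of the form \eqref{eq-tensor}. By \eqref{eq-ind0}, after enlarging $c$,
\[\rank L\le\prod_{p\mid N}(c/p)\cdot[K:K'].\]

By Lemma \ref{lem-kill}, the composite $M\xrightarrow{nf}L\xrightarrow{n}M$ acts as $n^2$ on $H=H^i(X_K,M)[1/N]$. So the kernel of
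\[H_{\tors}\to H^i(X_K,L)[1/N]_{\tors}\]
is killed by $n^2$. For each $\ell\nmid N$, the $\ell$-part of this kernel is generated by at most $\dim H^i(X_{K'},\FF_\ell)$ elements. Hence the kernel has order at most $n^{2b}$, where $b$ is the bound in Theorem 1(1). This step uses the fact that $b$ does not depend on $\ell$.

It remains to bound $H^i(X_K,L)_{\tors}$. We follow an argument of Gabber (see \cite{Sou}). The simplicial cochains $C^j(X_K,L)$ form a sublattice of $C^j(X_K,M)=C^j(X_{K'},\ZZ)$. Give the latter its standard Euclidean norm. The coboundary $\partial$ has operator norm at most a constant $c_2\ge2$. Since $f$ is an orthogonal projector, $C^{i-1}(X_K,L)$ is generated by vectors of norm at most $n$.

Let $k$ be the rank of $\partial C^{i-1}(X_K,L)$, so that $k\le c_0\rank L$. By Hadamard's inequality, this lattice has covolume at most $(c_2n)^k$ in its real span. Its saturation in $C^i(X_K,L)$ consists of integral vectors, so it has covolume at least $1$. The index of the first lattice in the second is $|H^i(X_K,L)_{\tors}|$. Altogether,
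\[\log|H_{\tors}|\le2b\log n+c_0\log(c_2n)\rank L.\]
This is the required bound.
\end{proof}

\begin{proof}[Proof of the Corollary]
Theorem 1 applies to $K_j'$ with $N$ equal to any divisor of $N_j$. For (1), take $N=N_j/\gcd(N_j,\ell)$. The assertion in degree $d$ then follows from $\chi(X_{K_j'})=[K:K_j']\,\chi(X_K)$.

For (2), note that $p_j\to\infty$, because $N_j$ is squarefree. Taking $N=p_j$ bounds the prime-to-$p_j$ torsion. Taking $N=N_j/p_j$ bounds the $p_j$-primary torsion. If $N_j\mid N_{j+1}$ for all $j$, the number of prime factors of $N_j$ tends to infinity, and so does $N_j/p_j$.
\end{proof}

\section{Examples}\label{sec-ex}

\subsection{Shimura curves}

Let $\mathbf G$ be the multiplicative group of an indefinite quaternion division algebra over $\QQ$. Then $d=1$ and $[K:K_0(N)]=\prod_{p\mid N}(p+1)$. Since $H^0(X_{K_0(N)},\FF_\ell)\ne0$, the factor $C/p$ in Theorem 1(1) cannot be replaced by $C/p^{1+\varepsilon}$.

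\subsection{The unitary case}

Let $\mathbf G$ be the group of unitary similitudes of a division algebra of degree $n=r+s$ over an imaginary quadratic field, with signature $(r,s)$ and $rs>0$. Then $d=rs$ and $\nu=n(n-1)/2$. For split and for inert primes $p\notin\Sigma$, the Iwahori level has index $p^\nu+O(p^{\nu-1})$. Theorem 1 gives, uniformly in $\ell\ne p$,
\[\dim H^i(X_{K_0(p)},\FF_\ell)=\begin{cases}|\chi(X_K)|\,p^\nu+O(p^{\nu-1})&\text{if }i=rs,\\ O(p^{\nu-1})&\text{if }i\ne rs.\end{cases}\]
It also gives $\log|H^i(X_{K_0(p)},\ZZ[1/p])_{\tors}|=O(p^{\nu-1}\log p)$ for all $i$. This includes the case $s=1$ of ball quotients, where the real rank is one.

\end{document}
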